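# The limiting law of the non-backtracking spectrum of sparse random graphs

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the empirical eigenvalue distribution of the non-backtracking matrix of $G(n,d/n)$, with $d$ fixed, converges to a deterministic law. The same holds for stochastic block models with bounded real edge weights. The law is given by a cavity recursion on the limiting Galton–Watson tree, which we solve near the spectral edge. For $G(n,d/n)$ with $d>1$, the support lies in the disc of radius $\sqrt d$ and contains the whole boundary circle. At each non-real point of that circle, the number of eigenvalues per vertex and per unit area jumps from $0$ to $(d-1)/(\pi d)$.

## 1. Introduction

### The model

Fix proportions $\pi_1,\dots,\pi_q>0$, a symmetric irreducible nonnegative matrix $(p_{ab})$, and probability laws $\mathcal W_{ab}=\mathcal W_{ba}$ on $[-L,L]\setminus\{0\}$. Each vertex of $[n]$ has a type, and the number $n_a$ of vertices of type $a$ satisfies $n_a/n\to\pi_a$. Vertices $v,v'$ of types $a,b$ are joined independently with probability $P_{vv'}=p_{ab}/n$. The edge receives an independent weight $w\sim\mathcal W_{ab}$. Call the resulting graph $G$.

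The non-backtracking matrix is indexed by oriented edges. It and its eigenvalue measure are
$$B_{ef}=w_f\mathbf 1\{e_2=f_1,\ e_1\ne f_2\},\qquad \mu_n=\frac1n\sum_i\delta_{\lambda_i(B)} .$$
Put $d_a=\sum_bp_{ab}\pi_b$. The mass of $\mu_n$ tends to $\bar d=\sum_a\pi_ad_a$. Define
$$K^{(j)}_{ab}=p_{ab}\pi_b\int w^{2j}\,d\mathcal W_{ab}.$$
These matrices are symmetric for $\langle f,g\rangle=\sum_a\pi_af_ag_a$. Let $\rho$ and $\psi>0$ be the Perron eigenvalue and eigenvector of $K^{(1)}$, with $\langle\psi,\psi\rangle=1$, and put $\mathsf K_j=\rho^{-j}K^{(j)}$.

We assume that the Perron eigenvalue of $K^{(0)}$ exceeds $1$. Otherwise all but $o(n)$ edges lie in tree components, and $\mu_n\to\bar d\,\delta_0$.

### Previous results

Krzakala et al. [8] introduced $B$ into community detection. Bordenave, Lelarge and Massoulié [3] located its outliers in block models with common expected degree $d$, and bounded the other eigenvalues by $\sqrt d+o(1)$. Stephan and Massoulié [13] extended this to weighted inhomogeneous graphs, with the bound $\max(\sqrt\rho,L)+o(1)$. McKenzie [9] recently proved $|\lambda_k(B)|\ge\sqrt d-o(1)$ for fixed $k$, for a class of unweighted graphs that includes the models of [3].

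These results concern extreme eigenvalues. For $G(n,p)$, Wang and Wood [14] found the limiting distribution when $np/\log n\to\infty$. At fixed mean degree, Saade, Krzakala and Zdeborová [11] studied it by the non-rigorous cavity method. To our knowledge, even the existence of a limit was open.

For adjacency matrices of *directed* graphs of fixed mean degree, limiting laws were proved by Sah, Sahasrabudhe and Sawhney [12] (independent entries) and by He and Huang [6] (regular digraphs). Coste and Zhu [4] found the outer radius of the law in [12].

### New results

**Theorem 1 (limiting law).** The measures $\mu_n$ converge weakly in probability to a deterministic measure $\mu$ supported in $\{|z|\le\sqrt\rho\}$. For almost every $z$,
$$\int\log|z-\lambda|\,d\mu(\lambda)=\bar d\log|z|+F(1/z),$$
where $F$ is defined from the tree recursion (5) by (7) and (8).

**Theorem 2 (density at the edge).** Assume $L<\sqrt\rho$. Let $|z_0|=\sqrt\rho$, and suppose that $z_0^2$ is not an eigenvalue of $K^{(1)}$; this excludes at most four points. With $\omega=\rho/z_0^2$ and $\psi^2$ the entrywise square, put
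$$\kappa=\big\langle\psi^2,\mathsf K_2(I-\mathsf K_2)^{-1}\psi^2\big\rangle+\operatorname{Re}\big\langle\psi^2,(I+\omega\mathsf K_1)(I-\omega\mathsf K_1)^{-1}\psi^2\big\rangle .$$
Then $\kappa>0$, and for every $f\in C_c(\mathbb C)$,
$$\lim_{r\downarrow0}\frac1{r^2}\int f\Big(\frac{z-z_0}r\Big)d\mu(z)=\frac1{\pi\rho\kappa}\int_{\operatorname{Re}(\bar z_0z)<0}f(z)\,d^2z .$$

Since the support is closed, it contains the whole circle $|z|=\sqrt\rho$. Every disc centred on the circle therefore contains linearly many eigenvalues. In particular, the radius in [13] is exact for these models when $L<\sqrt\rho$.

For an unweighted model with all $d_a=d>1$, we have $\psi=\mathbf 1$ and $\kappa=1/(d-1)$. The edge density is then
$$\frac{d-1}{\pi d},$$
whatever the angle and the community structure. Density is meant in the scaling sense of Theorem 2. We do not prove absolute continuity or determine the support in the interior of the disc.

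### Method

Theorem 1 requires a lower bound on a determinant. From [12] we take the idea of following a truncated product of singular values along a random walk, and the use of unique neighbours to spread near-null vectors. The matrix here has dependent rows, so the randomness in [12] is not available. We instead attach paths of random length, which reduces anticoncentration to the fact that a quadratic has two roots. A concavity argument over dyadic scales then removes the need for a prior estimate on the density of small singular values.

For Theorem 2 we write the non-Hermitian cavity recursion [2, 10] in hyperbolic 3-space, in the spirit of the geometric method of [5] for Hermitian operators. The key is a function that is subadditive at vertices and exactly multiplicative along edges.

Throughout, "whp" means with probability tending to $1$. Singular values are listed in **increasing** order, $\sigma_1\le\sigma_2\le\cdots$. The constant $C$ may change from line to line.

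## 2. The regularised determinant

For vertices $i,j$, possibly equal, and $t\neq\pm1$, set
$$X_{ij}(t)=\frac{t^2(E_{ii}+E_{jj})-t(E_{ij}+E_{ji})}{1-t^2}
=\frac{t\,(e_i-e_j)(e_i-e_j)^T}{2(1-t)}-\frac{t\,(e_i+e_j)(e_i+e_j)^T}{2(1+t)}.\tag{1}$$
For $u\notin\mathbb R$ let $H_G(u)=I+\sum_{\{i,j\}\in E}X_{ij}(uw_{ij})$. This matrix is complex symmetric. The weighted Ihara–Bass formula [1, 15] states that, for any finite weighted graph,
$$\det(I-uB)=\det H_G(u)\prod_{e\in E}(1-u^2w_e^2).\tag{2}$$

The number of edges meeting a set $S$ is dominated by $\mathrm{Bin}(|S|n,C/n)$. A Chernoff bound and a union bound show that whp
$$\sum_{v\in S}\deg v\le C|S|\log(en/|S|)\quad\text{for all }S\ne\emptyset.\tag{3}$$
On this event the $j$-th largest degree is at most $C\log(en/j)$, so $\sum_v\deg(v)^2\le Cn$. Hence $\|H_G(u)\|_F^2\le C_un$, and Schur's inequality gives $\sum_i(1+|\lambda_i(B)|^2)\le Cn$.

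On a bounded set $\mathcal D$, the functions $\log|1-u\lambda|$ and $\log|u-\lambda|$ of $u$ have $L^2$ norm at most $C(1+|\lambda|^2)$. Thus, on the event (3), every subgraph $G'$ of $G$ satisfies
$$\big\|\log|\det H_{G'}(\cdot)|\big\|_{L^2(\mathcal D)}\le Cn.\tag{4}$$

### The tree recursion

Let $\mathbb T$ be the weighted Galton–Watson tree in which a vertex of type $a$ has $\mathrm{Poisson}(p_{ab}\pi_b)$ children of type $b$. Write $E_a$ for expectation when the root $o$ has type $a$.

We use the standard local convergence in probability of $G$ to $\mathbb T$ [7, Chapter 3]. Seen from an edge, the limit consists of two independent trees whose roots are joined. The root types $(a,b)$ have intensity $\frac12\pi_a\pi_bp_{ab}$ per vertex.

For $\eta>0$ put
$$\mathcal H=\begin{pmatrix}H&\eta\\-\eta&\bar H\end{pmatrix}.$$
Since $\bar H=H^*$, we have $\det\mathcal H=\det(H^*H+\eta^2)$ and $\|\mathcal H^{-1}\|\le1/\eta$. The upper right block of $\mathcal H^{-1}$ is $-\eta(H^*H+\eta^2)^{-1}$.

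Regard $\mathcal H$ as a matrix of $2\times2$ blocks indexed by vertices. Identify $x=(g,y)\in\mathbb C\times\mathbb R$ with $\left(\begin{smallmatrix}g&y\\-y&\bar g\end{smallmatrix}\right)$, whose determinant is $|x|^2=|g|^2+y^2$. Identify a complex number $g$ with $(g,0)$.

On a finite rooted tree, Schur's formula gives $(\mathcal H^{-1})_{oo}=(1+x)^{-1}$, where
$$x=(0,\eta)+\sum_i\phi_i(x_i).\tag{5}$$
The sum is over the children of the root, and $x_i$ is the value for the subtree at $i$. For an edge with $t=uw$, $s=t^2$ and $c=1-s$, the map is
$$\phi(x)=\frac sc-\frac tc\Big(x+\frac1c\Big)^{-1}\frac tc=\frac{\big(s(g+\bar c|x|^2),\ |s|y\big)}{\mathcal N(x)},\qquad \mathcal N(x)=1+2\operatorname{Re}(cg)+|c|^2|x|^2.\tag{6}$$

The resolvent is approximately local. Suppose two finite graphs have the same ball of radius $k+1$ around a vertex or edge $O$. Let $\chi$ be multiplication by $(1-\operatorname{dist}(\cdot,O)/k)_+$, viewed as a map from the first graph to the second. Then
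$$\mathcal H'^{-1}\chi-\chi\mathcal H^{-1}=\mathcal H'^{-1}(\chi\mathcal H-\mathcal H'\chi)\mathcal H^{-1}.$$
The middle factor is supported on edges of the ball and has entries $O(1/k)$. So the resolvent entries at $O$ differ by at most $C\Delta_k/(k\eta^2)$, where $\Delta_k$ is the maximal degree within distance $k$. On $\mathbb T$ we have $\Delta_k/k\to0$ almost surely, by Borel–Cantelli and the superexponential tails of the Poisson law.

The values of $x$ on truncations of $\mathbb T$ therefore converge, locally uniformly in $(u,\eta)$, to a solution $x=x(\mathbb T)$ of (5). By (5) and (6), $y\ge\eta$ and $|x|\le C(1+\deg o)$, with $C$ locally uniform in $(u,\eta)$.

Local convergence now shows that the singular value distribution of $H_G(u)$ converges in probability to the law $\nu_u$ determined by
$$\int\frac{\eta\,d\nu_u(\sigma)}{\sigma^2+\eta^2}=\sum_a\pi_aE_a\frac y{|1+x|^2}\qquad(\eta>0).\tag{7}$$
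Define
$$F(u,\eta)=\frac12\int\log(\sigma^2+\eta^2)\,d\nu_u+\frac12\sum_{a,b}\pi_a\pi_bp_{ab}\int\log|1-u^2w^2|\,d\mathcal W_{ab},\qquad F(u)=\lim_{\eta\downarrow0}F(u,\eta).\tag{8}$$
By the Frobenius bound, $F(u,\eta)$ is the limit in probability of
$$F_n(u,\eta)=\frac1{2n}\log\det\mathcal H+\frac1n\sum_e\log|1-u^2w_e^2|.$$

Put $\Lambda(u)=\int\log\sigma\,d\nu_u$. Letting $\eta\downarrow0$ shows that $\Lambda(u)$ is an asymptotic upper bound in probability for $n^{-1}\log|\det H_G(u)|$. Together with (4), this gives $\Lambda(u)>-\infty$ for almost every $u$. Sections 3–5 prove the matching lower bound, and hence the following.

**Proposition 3.** If $u$ is uniform in a disc $\mathcal D$ and independent of $G$, then $n^{-1}\log|\det H_G(u)|-\Lambda(u)\to0$ in probability.

**Proof of Theorem 1.** By (2) and Proposition 3, the potentials $U_n(z)=\int\log|z-\lambda|\,d\mu_n$ converge locally in measure, in probability, to $U(z)=\bar d\log|z|+F(1/z)$. On the event (3) they are bounded in $L^2_{\rm loc}$, so the convergence holds in $L^1_{\rm loc}$. The bound $\int(1+|\lambda|^2)\,d\mu_n\le C$ gives tightness and shows that each weak limit point has potential $U$. Thus $\mu_n\to\mu=\Delta U/2\pi$.

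The quantity $E\|B^k\|_F^2$ is a sum over pairs of non-backtracking walks with the same first and last edges. Pairs whose union contains a cycle contribute $O_k(1)$. In every other pair, both walks are the same path. Hence
$$E\int|\lambda|^{2k}d\mu_n\le n^{-1}E\|B^k\|_F^2\le C\rho^k+o(1),$$
with $C$ independent of $k$. This proves the support bound. ∎

Likewise $E|\operatorname{tr}B^k|=O_k(1)$, so $\int\lambda^kd\mu=0$ for $k\ge1$. Expanding the logarithm gives
$$F(u)=0\quad\text{for almost every }|u|<\rho^{-1/2}.\tag{9}$$

## 3. Near-null vectors are spread out

Given $\alpha>0$, colour a fixed set of $\lfloor\alpha n_a\rfloor$ vertices of each type $a$ red, and the other vertices blue. Call these sets $\mathcal R$ and $\mathcal B$.

A *private neighbour* of $v\in S$ is a vertex $v'\notin S$ whose only neighbour in $S$ is $v$, such that $v$ and $v'$ are blue and $|w_{vv'}|\ge\alpha$.

**Lemma 4.** There are $\alpha\in(0,1/4)$ and $C$, depending only on the model, such that whp every nonempty $S$ with $|S|\le2\alpha n$ satisfies at least one of the following.

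- (a) At least $\alpha|S|$ vertices of $S$ have a private neighbour.
- (b) The induced graph $G[S]$ has more than $|S|/(C\log(en/|S|))$ components.

**Proof.** Let $\varphi>0$ be a Perron vector of $K^{(0)}$. Its eigenvalue exceeds $1$. So for small $\epsilon$, the vector $f=\mathbf 1-\epsilon\varphi\in(0,1)^q$ satisfies, for some $\gamma>0$,
$$\exp\big(3\gamma-d_a+(K^{(0)}f)_a\big)\le f_a\quad\text{for all }a.$$
For blue $v$ of type $a$, put $\theta_v=e^{-d_a}$ and $f_v=f_a$. For red $v$, put $\theta_v=1$ and $f_v=f_*:=\exp(3\gamma+\max_ad_a)$. If $\alpha$ is small and $n$ is large, then
$$e^{2\gamma}\theta_v\exp\Big(\sum_{v'}P_{vv'}f_{v'}\Big)\le f_v\quad\text{for all }v.$$

Give a forest in the complete graph the weight $\prod_v e^{2\gamma}\theta_v\prod_eP_e$, where the products run over its vertices and edges. By the last inequality and induction on height, the trees rooted at $v$ have total weight at most $f_v\le f_*$. So for $1\le j\le n$, the forests with at most $j$ components have total weight at most $(ef_*n/j)^j$.

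Fix $S$ of size $m\le2\alpha n$, and $S'\subset S$ with $|S'|<\alpha m$. For $v'\notin S$, consider the event that $v'$ is a private neighbour of some vertex of $S\setminus S'$. These events are independent of each other and of $G[S]$. For large $n$, their probabilities sum to at least
$$\sum_{v\in S}\log(1/\theta_v)-o_\alpha(1)m,$$
where $o_\alpha(1)\to0$ as $\alpha\to0$. There are $e^{o_\alpha(1)m}$ choices of $S'$. Hence, for small $\alpha$,
$$\Pr\big(\text{(a) fails}\mid G[S]\big)\le e^{\gamma m}\prod_{v\in S}\theta_v .$$

Let $j=m/(C\log(en/m))$. By a union bound over spanning forests, the probability that some set of size $m$ fails both (a) and (b) is at most $e^{-\gamma m}(ef_*n/j)^j$. For large $C$ this is at most $e^{-\gamma m/2}$. Failure of (b) requires $j\ge1$, and the least $m$ for which this holds tends to infinity. Summing over $m$ proves the lemma. ∎

Fix this $\alpha$ from now on.

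**Lemma 5.** Let $\delta>0$. Let $u$ be uniform in a compact set $\mathcal K\subset\mathbb C\setminus\mathbb R$ of positive area, independently of $G$. There is $C$ such that the following holds with probability at least $1-\delta-o(1)$.

Let $G'$ be obtained from $G$ by deleting any set of edges that have a red endpoint. Let $1\le k\le n$ and $|S|\le2\alpha n$. Then there is a set $Z$ of fewer than $k/4$ vertices such that every $x\in\mathbb C^n$ vanishing on $Z$ satisfies
$$\|x\|\le e^{C\sqrt{n/k}}\big(\|H_{G'}(u)x\|+\|x_{S^c}\|\big).$$

**Proof.** *Small subgraphs.* Let $\Gamma$ be a connected subgraph of $G$ with at most $m$ edges, and let $U\subset V(\Gamma)$. By the rank-one decomposition (1),
$$\det\big(H_\Gamma(u)_{UU}\big)\prod_{e\in\Gamma}(1-u^2w_e^2)$$
is a polynomial in $u$ of degree at most $2m$ with constant term $1$. If its modulus is below $e^{-2m^4}$, call the vertices of $U$ *$m$-resonant*. Otherwise Cramer's rule gives $\|(H_\Gamma(u)_{UU})^{-1}\|\le e^{Cm^4}$.

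In the resonant case, one of the linear factors $1-u\lambda$ of the polynomial has modulus below $e^{-m^3}$. Given $G$, this has probability at most $Cme^{-2m^3}$. The expected number of pairs $(\Gamma,U)$ is at most $ne^{Cm^2}$. So the expected number of $m$-resonant vertices is at most $Cne^{-2m}$.

By Markov's inequality, with probability at least $1-\delta$ there are at most $Cne^{-m}$ such vertices, for every $m\ge1$ simultaneously. We work on this event and on those of (3) and Lemma 4.

*Peeling.* Put $\ell=\log(en/k)$ and $H=H_{G'}(u)$. By (3), fewer than $\alpha k/16$ vertices have degree above $C\ell$; call them *heavy*. Take $m=\lceil C'\ell^2\rceil$ with $C'$ large, so that fewer than $k/16$ vertices are $m$-resonant. Let $S_0$ be $S$ without its heavy and $m$-resonant vertices.

While $|S_j|\ge k/8$, define $S_{j+1}=S_j\setminus U$, where $U$ and a set of rows $U'$ are chosen as follows.

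- If (a) holds for $S_j$, at least $\alpha|S_j|/2$ of its vertices have a non-heavy private neighbour. Let $U$ be these vertices, and let $U'$ contain one such neighbour for each.
- Otherwise $G'[S_j]$ has at least $|S_j|/(C\ell)$ components. By (3), at least half of them meet at most $m$ edges each. Let $U=U'$ be the union of these components.

In both cases $H_{U',S_j\setminus U}=0$, and $H_{U',U}$ has an inverse of norm at most $e^{C\ell^8}$. In the first case this matrix is diagonal up to a permutation, with entries bounded away from zero. In the second case, apply non-resonance to each component, taking for $\Gamma$ that component together with all edges of $G'$ that meet it.

Each round removes a fraction at least $1/(C\ell)$ of $S_j$, so there are at most $C\ell^2$ rounds. Let $Z$ consist of the final set $S_j$, the heavy vertices and the $m$-resonant vertices. Then $|Z|<k/4$.

The submatrix of $H$ on the non-heavy vertices has norm at most $C\ell$. So if $x$ vanishes on $Z$, each round gives
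$$\|x_U\|\le e^{C\ell^8}\big(\|Hx\|+C\ell\|x_{S_j^c}\|\big).$$
Iterating gives $\|x\|\le e^{C\ell^{10}}(\|Hx\|+\|x_{S^c}\|)$. Finally, $\ell^{10}\le C\sqrt{n/k}$. ∎

## 4. Attaching paths of random length

### Parameters

Fix $\delta\in(0,1)$ and put $p_*=\alpha^2/(2q^2)$. Choose integers $R$ and $J$ with
$$R\ge48/(p_*\delta),\qquad3(1-p_*/4)^J\le\delta/2.\tag{10}$$

For each ordered pair of types $(a,b)$, fix a sequence $a=a_0,a_1,\dots,a_j=b$ with $j\ge1$ and all $p_{a_{i-1}a_i}>0$. For $1\le\ell\le R$, the *pattern* $(a,b,\ell)$ is this sequence preceded by $\ell$ copies of $a_0,a_1$.

Fix a nonzero *nominal weight* in the support of each weight law. For given $a,b$, the products $\prod_e(uw_e)$ of nominal values along the $R$ patterns are monomials in $u$ of distinct positive degrees. Outside a finite set of $u$, they differ from each other and from $\pm1$.

Choose a compact set $\mathcal K\subset\mathcal D\setminus\mathbb R$ that avoids this finite set and contains a fraction at least $1-\delta$ of $\mathcal D$. Until the end of Section 5, $u$ is uniform in $\mathcal K$, and $C$ may depend on the model, $\delta$ and $\mathcal K$.

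Choose small windows around the nominal weights. A path *fits* a pattern if it has that sequence of types and its weights lie in the windows. Its *parameter* is $t=\prod_e(uw_e)$. If the windows are small enough, then uniformly on $\mathcal K$:

- parameters are bounded, and bounded away from $\pm1$;
- parameters for the same $(a,b)$ and different $\ell$ are at distance at least $1/C$.

### Exposing the graph

Reveal $G[\mathcal R]$ and $G[\mathcal B]$. A *kit* is a collection of distinct components of $G[\mathcal R]$, one for each pattern, each of which is an oriented path fitting the interior of its pattern. By local convergence, whp we can select at least $n/C$ disjoint kits.

Let $\mathsf Q$ be the following law on the edges between a kit and $\mathcal B$. Choose $(a,b,\ell)$ uniformly. Choose independent uniform blue vertices $i,j$ of types $a,b$. Join them to the two ends of the corresponding path, with weights conditioned to lie in their windows. Add no other edges.

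The true law of these edges dominates $\mathsf Q/C$. It is therefore a mixture of $\mathsf Q$, with weight $1/C$, and another law. Different kits are independent, so whp at least $n/C$ kits use the $\mathsf Q$ component, after increasing $C$.

Let $T\le n/C$ be a deterministic integer. Reserve the first $T$ of these kits and reveal everything else. The reserved kits then attach independently, each with law $\mathsf Q$. This construction does not depend on $u$ and does not change the law of $G$.

Let $V_0$ be the set of vertices outside the reserved kits. Its size $N\ge n-CT$ is deterministic. We take $T/n$ small enough that $N\ge n/2$ and $3T+2\le n/4$. Let $G_\tau$ be the graph in which only the first $\tau$ reserved kits have been attached, so that $G_T=G$.

### Eliminating the paths

Consider a path with edge values $t_e=uw_e$. Direct multiplication shows that $(H^{-1})_{vv'}$ is the product of the $t_e$ between $v$ and $v'$. By (2), $\det H=\prod(1-t_e^2)^{-1}$. With $t=\prod t_e$, the interior block therefore has determinant $(1-t^2)\prod(1-t_e^2)^{-1}$. The Schur complement on the endpoints is
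$$\begin{pmatrix}1&t\\t&1\end{pmatrix}^{-1}=I+X(t).$$

Let $M_\tau$ be the Schur complement of $H_{G_\tau}(u)$ on $V_0$. The computation above gives
$$M_0=H_{G[V_0]}(u),\qquad M_{\tau+1}=M_\tau+X_{ij}(t),\qquad|\det H_G(u)|\ge e^{-CT}|\det M_T|,\tag{11}$$
where $i,j,t$ are the endpoints and parameter of the newly attached path.

Each $x\in\mathbb C^{V_0}$ has a unique extension $\hat x\in\mathbb C^n$, linear in $x$, with $H_{G_\tau}\hat x=(M_\tau x,0)$. Since $\|\hat x\|\ge\|x\|$, the min–max principle gives
$$\sigma_i(M_T)\ge\sigma_i(H_G(u))\qquad(i\le N).\tag{12}$$

Put $\beta_k=e^{-C\sqrt{n/k}}$. Call a symmetric matrix $M$ on $V_0$ *good* if $\|M\|_F^2\le Cn$ and the following holds. For all $1\le k\le n$ and all $S\subset\mathcal B$ with $|S|\le\alpha n$, there is a subspace of codimension less than $k/4$ on which
$$3\beta_k\|x\|\le\|Mx\|+\|x_{\mathcal B\setminus S}\|.\tag{13}$$

Apply Lemma 5 to $\hat x$ and $S\cup\mathcal R$, and use (3) for the Frobenius bound. For suitable constants, all of $M_0,\dots,M_T$ are good with probability at least $1-\delta-o(1)$.

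### One step

Write $D_k(M)=\prod_{i>k}\sigma_i(M)$. This is the maximum of $|\det(Y'^TMY)|$ over matrices $Y,Y'$ with $N-k$ orthonormal columns.

**Lemma 6.** Let $M$ be good, let $M'=M+X_{ij}(t)$ with $(i,j,t)$ drawn from $\mathsf Q$, and let $0\le k\le n/4-2$.

1. Always, $D_{k+2}(M')\ge D_k(M)/C$.
2. With probability at least $1-2/R$, $D_k(M')\ge D_k(M)/C$.
3. If $k\ge1$, then with probability at least $p_*$, $D_{k-1}(M')\ge e^{-C\sqrt{n/k}}D_k(M)$.

**Proof.** The identity $\det(A+\xi\zeta^T)=\det A+\zeta^T\operatorname{adj}(A)\xi$ implies
$$D_k(A+\xi\zeta^T)\le D_k(A)+\|\xi\|\|\zeta\|D_{k+1}(A).$$
Using it twice with (1) gives $D_k(M)\le C\sum_{r=0}^2D_{k+r}(M')$. The Frobenius bound gives $\sigma_{k+2}(M')\le C$. Part 1 follows.

For the other parts, let $Y$ have $N-k'$ orthonormal columns, chosen as a function of $M,i,j$. By (1),
$$f(t)=(1-t^2)\det\big(Y^T(M+X_{ij}(t))Y\big)$$
is a polynomial of degree at most $2$. By interpolation at three separated points, at most two values of $\ell$ admit a parameter $t$ with $|f(t)|<(|f(0)|+|f'(0)|)/C$. So, given $i,j$, with probability at least $1-2/R$,
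$$D_{k'}(M')\ge\big(|f(0)|+|f'(0)|\big)/C.\tag{14}$$

Takagi's factorisation gives an orthonormal basis $x_1,\dots,x_N$ with $Mx_r=\sigma_r\bar x_r$. Taking $Y=(x_{k+1},\dots,x_N)$ gives $f(0)=D_k(M)$, which proves part 2.

Each ordered blue pair $(i,j)$ has probability at least $(qn)^{-2}$. For part 3 it therefore suffices to find, for at least $\alpha^2n^2$ such pairs, a matrix $Y$ with $N-k+1$ columns and
$$|f(0)|+|f'(0)|\ge e^{-C\sqrt{n/k}}D_k(M).$$
We may assume $D_k(M)>0$. If $\sigma_k>\beta_k^2\sqrt{k/n}$, take $Y=(x_k,\dots,x_N)$. So assume $\sigma_k\le\beta_k^2\sqrt{k/n}$.

*Case $k\ge2$.* For $r\le k/2$, the plane spanned by $x_{2r-1},x_{2r}$ contains a nonzero vector with $x^TMx=0$. These vectors span a space $V$ of dimension $\lfloor k/2\rfloor$, on which $x^TMx=0$ and $\|Mx\|\le\beta_k\|x\|$. Let $\Pi$ be the orthogonal projection onto $V$, and let
$$S=\{i\in\mathcal B:\ \Pi_{ii}>\beta_k^2k/(12n)\}.$$

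Suppose $|S|\le\alpha n$. The subspace in (13) then meets $V$ in dimension at least $k/12$. Averaging over an orthonormal basis of the intersection produces a unit vector in it with $\|x_{\mathcal B\setminus S}\|\le\beta_k$. This contradicts (13). Hence $|S|>\alpha n$.

Let $i,j\in S$. Normalise $\Pi e_i$ and $\Pi e_j$, and adjust a phase so that their inner product is nonnegative. Their normalised sum $x\in V$ satisfies $|x(i)x(j)|\ge\frac12\sqrt{\Pi_{ii}\Pi_{jj}}$.

With $Y=(x,x_{k+1},\dots,x_N)$ we have $Y^TMY=\operatorname{diag}(0,\sigma_{k+1},\dots,\sigma_N)$. Thus
$$|f'(0)|=2|x(i)x(j)|D_k(M)\ge\frac{\beta_k^2k}{12n}D_k(M).$$

*Case $k=1$.* Now (13) holds on the whole space. So every unit vector with $\|Mx\|\le\beta_1$ has more than $\alpha n$ blue coordinates of modulus above $\beta_1/\sqrt n$. Let
$$\Gamma=x_1x_1^T+\sum_{r\ge2}\frac{\sigma_1}{\sigma_r}x_rx_r^T .$$
Then $M\Gamma=\sigma_1I$ and $\|\Gamma e_j\|\ge|x_1(j)|$.

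More than $\alpha n$ blue vertices $j$ satisfy $|x_1(j)|>\beta_1/\sqrt n$. For each of them, the unit vector $x=\Gamma e_j/\|\Gamma e_j\|$ satisfies $\|Mx\|\le\beta_1$. Hence $|\Gamma_{ij}|\ge\beta_1^2/n$ for more than $\alpha n$ blue vertices $i$. Taking $Y=(x_1,\dots,x_N)$ gives $f'(0)=-2\Gamma_{ij}D_1(M)$, which completes the proof. ∎

### Many steps

**Lemma 7.** Let $k\ge1$ and $\tau+Jk\le T$. There is a random integer $k'\ge0$ with $E(2^{k'}-1)\le\delta$ such that, whenever $M_0,\dots,M_T$ are all good,
$$\log D_{k'}(M_{\tau+Jk})\ge\log D_k(M_\tau)-C\sqrt{kn}.$$

**Proof.** We follow an index $I$, initially $k$, through epochs $r=k,k-1,\dots,1$ of $J$ steps each. At each step of epoch $r$, apply Lemma 6 at the current index.

- If $I\ge r$ and the event in part 3 occurs, decrease $I$ by $1$.
- Otherwise, if the event in part 2 occurs, leave $I$ unchanged.
- Otherwise, increase $I$ by $2$.

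If the current matrix is not good, proceed as though both events had occurred. The index never exceeds $3T$.

During epoch $r$ put $Z=I-r+1\ge0$. Given the past, the expectation of $2^Z$ is multiplied in one step by at most $1-\frac{p_*}2\mathbf 1_{Z\ge1}+\frac6R$. Therefore
$$E(2^{Z_{\rm new}}-1)\le(1-p_*/4)\,E(2^Z-1)+6/R.$$
If $E(2^Z-1)\le3$ at the start of an epoch, then by (10) it is at most $\delta$ at the end. It is then at most $2\delta+1\le3$ at the start of the next epoch. Let $k'$ be the final index.

If the matrices are good, each step of epoch $r$ decreases $\log D_I$ by at most $C\sqrt{n/r}$. These losses sum to at most $C\sqrt{kn}$. ∎

## 5. Proof of Proposition 3

Lemma 7 takes many steps to remove each singular value, so a single comparison by interlacing is not enough. We apply it on a sequence of scales.

Take $\varepsilon>0$ small and then $r$ large. The constants $C$ depend on neither. Put
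$$k_j=2^{r-j}\lfloor2^{-r}\varepsilon n\rfloor\quad(1\le j\le r),\qquad\tau_j=J\sum_{i<j}k_i,\qquad T=\tau_{r+1}\le J\varepsilon n.$$
Define the *deficit*
$$\Phi_\tau(k)=\big(n(\Lambda(u)-\delta)-\log D_k(M_\tau)\big)_+ .$$
It is convex in $k$, because the singular values are increasing.

**The deficit vanishes at a larger index.** Since $T-\tau_j\le2Jk_j$, the matrix $M_T-M_{\tau_j}$ has rank at most $4Jk_j$. Interlacing and (12) give
$$\log D_{6Jk_j}(M_{\tau_j})\ge\sum_{2Jk_j<i\le N-4Jk_j}\log\sigma_i(H_G(u)).$$
Let $Q_u$ be the quantile function of $\nu_u$. The right side, divided by $n$, converges in probability to $\int_{a}^{1-b}\log Q_u$ for some $0<a,b\le C\varepsilon$. For almost every $u$, the function $\log Q_u$ is integrable on $(0,1)$, with integral $\Lambda(u)$.

So if $\varepsilon$ is small enough, independently of $r$, then with probability at least $1-\delta-o(1)$,
$$\Phi_{\tau_j}(6Jk_j)=0\qquad(1\le j\le r).\tag{15}$$

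**The deficit contracts.** By (4), (11) and the bound $\Lambda\le C$ on $\mathcal K$, we have $\Phi_0(0)\le Cn$ with probability at least $1-\delta-o(1)$.

Apply Lemma 7 at $(\tau_j,k_j)$ to obtain $k'_j$, and set $k'_0=0$. Whp $k'_{j-1}\le k_j/2$ for all $j\le r$. Also $k'_r=0$ with probability at least $1-\delta$.

Suppose that all these events hold and that all the matrices are good. Convexity between $k'_{j-1}$ and $6Jk_j$, together with (15), gives
$$\Phi_{\tau_{j+1}}(k'_j)\le\Phi_{\tau_j}(k_j)+C\sqrt{k_jn}\le\Big(1-\frac1{12J}\Big)\Phi_{\tau_j}(k'_{j-1})+C\sqrt{k_jn}.$$
Iterating,
$$\Phi_T(0)\le C\Big(1-\frac1{12J}\Big)^rn+C\sqrt\varepsilon\,n.$$

For small $\varepsilon$ and large $r$, this and (11) imply
$$n^{-1}\log|\det H_G(u)|\ge\Lambda(u)-2\delta$$
with probability at least $1-4\delta-o(1)$. The set $\mathcal K$ omits at most a fraction $\delta$ of $\mathcal D$, and $\delta$ is arbitrary. The upper bound was proved in Section 2. ∎

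## 6. Proof of Theorem 2

The first term of $\kappa$ is positive, because $\mathsf K_2$ is nonnegative, nonzero and entrywise at most $(L^2/\rho)\mathsf K_1$. The second is nonnegative, because $\mathsf K_1$ is self-adjoint with spectrum in $[-1,1]$.

Let $u$ range over a small disc around $u_0=1/z_0\notin\mathbb R$. In this section put
$$\varepsilon=\rho|u|^2-1,\qquad\xi_i=w_i^2/\rho .$$
Then $s_i=\rho u^2\xi_i$ and $|s_i|=(1+\varepsilon)\xi_i$. We take the disc so small that $(1+|\varepsilon|)^2L^2/\rho\le\vartheta<1$ and $I-\rho u^2\mathsf K_1$ has a bounded inverse.

For a function $f$ of the rooted tree, write $f_i$ for its value on the subtree at child $i$. Set $\mathbf Ef=(E_af)_a$ and $\mathbb Ef=\langle\psi,\mathbf Ef\rangle$, and take the norms $\|f\|_p$ with respect to $\mathbb E$. The children form a Poisson process, so
$$\mathbf E\sum_i\xi_i^jf_i=\mathsf K_j\mathbf Ef,\qquad\mathbb E\sum_i\xi_if_i=\mathbb Ef.$$
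Under each $E_a$, expectations of sums over distinct children factorise. In particular, $\|\sum_if_i\|_p\le C_p\|f\|_p$.

### Three linear estimates

**(L1)** *If $f$ has all moments and $0\le f\le\eta+\sum_i|s_i|f_i$, then $\|f\|_p\le C_p(\eta+\|f\|_1)$.*

For an integer $p\ge2$, expanding the $p$-th power gives $\mathbb Ef^p\le\vartheta\,\mathbb Ef^p+C_p(\eta+\|f\|_{p-1})^p$. Now use induction on $p$.

The same expansion shows that the martingale defined by $W^{(0)}=\psi_{\text{root type}}$ and $W^{(k+1)}=\sum_i\xi_iW_i^{(k)}$ is bounded in every $L^p$. Its limit satisfies $W=\sum_i\xi_iW_i$ and $\mathbf EW=\psi$.

**(L2)** *If $f\in L^2$ and $f=\sum_is_if_i+r$, then $\|f\|_2\le C\|r\|_2$.*

The Poisson variance formula gives $\|f\|_2\le\sqrt\vartheta\,\|f\|_2+C|\mathbf Ef|+\|r\|_2$. Also $(I-\rho u^2\mathsf K_1)\mathbf Ef=\mathbf Er$.

**(L3)** *If $f\in L^2$ and $f=\sum_i\xi_if_i+r$, then $\|f-(\mathbb Ef)W\|_2\le C\|r\|_2$.*

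Apply the argument for (L2) to $f-(\mathbb Ef)W$. Its mean vector lies in $\psi^\perp$, where $I-\mathsf K_1$ is invertible.

### A subadditive function

For $x=(g,y)$ with $y>0$, define
$$h(x)=|x|^2/y\ \ge|x|.$$
By Cauchy–Schwarz, $h(x+x')\le h(x)+h(x')$. From (6) we get $|\phi(x)|^2=|s|^2|x|^2/\mathcal N(x)$, and hence the exact identity
$$h(\phi(x))=|s|\,h(x).$$
So the solution of (5) satisfies
$$h=\eta+\sum_i|s_i|h_i-\Gamma,\qquad\Gamma\ge0.\tag{16}$$

Put
$$\theta=\mathbb Eh,\qquad A=\mathbb Ey,\qquad m=\mathbb E1,$$
so that $0<m\eta\le A\le\theta$. By the bounds of Section 2, $h$ has all moments, and $\theta$ and $A$ are continuous in $(u,\eta)$. By (L1), $\|h\|_p\le C_p\theta$.

Write $\phi(x)=(g^\phi,y^\phi)$. Each of the following estimates holds for all $x$:
$$\begin{aligned}
g^\phi&=sg+O(h^2),&\quad g^\phi&=s(g+\bar c|x|^2)+O(h|g|+h^3),\\
y^\phi&=|s|y+O(h|g|+h^3),&\quad y^\phi&=|s|y\big(1-2\operatorname{Re}(cg)-|c|^2y^2\big)+O(h^2|g|+h^5).
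\end{aligned}\tag{17}$$
For $h\le1/10$ they are Taylor expansions of (6). For $h>1/10$ they follow from $|x|,|\phi(x)|\le h$. This is how $h$ controls the pole of $\phi$.

### Step 1: first-order behaviour

In Steps 1 and 2, $o(\cdot)$ is uniform as $|u-u_0|+\theta\to0$. Step 3 shows that this regime is attained.

By (17) and (L2), $\|g\|_2=O(\theta^2)$. Interpolating with $|g|\le h$ gives $\|g\|_p=o(\theta)$ for every $p$. Taking means in the equation for $y$ gives
$$m\eta+\varepsilon A=O(\theta^3).\tag{18}$$
In particular, $\eta=o(\theta)$.

In (16) we have $\mathbb E\Gamma=m\eta+\varepsilon\theta=o(\theta)$ and $\|\Gamma\|_4=O(\theta)$. Hence $\|\Gamma\|_2=o(\theta)$. Applying (L3) to $y$ and to $h$, and interpolating, gives
$$y=AW+o(\theta),\qquad h=\theta W+o(\theta)\qquad\text{in every }L^p.\tag{19}$$
Since $hy=y^2+|g|^2$, it follows that
$$\frac A\theta\Big(1-\frac A\theta\Big)=o(1).\tag{20}$$

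### Step 2: a cubic equation

Put $\zeta=g+A^2W^2$. We have $s_i\bar c_i=\omega\xi_i-\xi_i^2+o(1)$. So (17) and (19) give, in $L^2$,
$$\zeta=\omega\sum_i\xi_i\zeta_i+A^2\sum_{i\ne j}\xi_i\xi_jW_iW_j+o(\theta^2).$$
Let $V=\mathsf K_2\mathbf EW^2$. Since $\mathbf EW^2=\psi^2+V$, we have $V=\mathsf K_2(I-\mathsf K_2)^{-1}\psi^2$.

Take expectations in the equation for $\zeta$, first directly and then after multiplying by $W=\sum_i\xi_iW_i$. Also expand $W^3$. With entrywise products, the results are
$$\begin{aligned}
\mathbf E\zeta&=A^2(I-\omega\mathsf K_1)^{-1}\psi^2+o(\theta^2),\\
(I-\omega\mathsf K_2)\mathbf E[W\zeta]&=\psi\,\mathbf E\zeta+2A^2\psi V+o(\theta^2),\\
(I-\mathsf K_3)\mathbf EW^3&=\psi^3+3\psi V.
\end{aligned}$$

Now take means in the last expansion of (17). Use (19), the identity $|c|^2-2\operatorname{Re}c=|s|^2-1$, and $\mathsf K_1\psi=\psi$:
$$\begin{aligned}
m\eta+\varepsilon A&=A\,\mathbb E\sum_i\xi_iW_i\Big(2\operatorname{Re}\big((1-\omega\xi_i)\zeta_i\big)-(1-\xi_i^2)A^2W_i^2\Big)+o(\theta^3)\\
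&=2A\operatorname{Re}\big\langle\psi,(I-\omega\mathsf K_2)\mathbf E[W\zeta]\big\rangle-A^3\big\langle\psi,(I-\mathsf K_3)\mathbf EW^3\big\rangle+o(\theta^3)\\
&=A^3\Big(2\operatorname{Re}\big\langle\psi^2,(I-\omega\mathsf K_1)^{-1}\psi^2\big\rangle-\langle\psi^2,\psi^2\rangle+\langle\psi^2,V\rangle\Big)+o(\theta^3).
\end{aligned}$$
The bracket equals $\kappa$, so
$$m\eta+\varepsilon A=\kappa A^3+o(\theta^3).\tag{21}$$

### Step 3: the solution is small

Choose $\theta_0>0$ small, and then $r_0>0$ much smaller. In the connected region
$$\Omega=\{|u-u_0|<r_0,\ 0<\eta<r_0\},$$
consider the relatively closed set $\Omega_0=\{\theta\le\theta_0,\ A\ge\theta/2\}$.

On $\Omega_0$, (20) gives $A>2\theta/3$, and (21) gives $\kappa A^3/2\le m\eta+\varepsilon A$. Hence
$$\theta\le C(\eta^{1/3}+|\varepsilon|^{1/2})<\theta_0/2.$$
So $\Omega_0$ is also open.

It is nonempty. Fix $u$ with $\varepsilon<0$. Then (16) gives $|\varepsilon|\theta\le m\eta$, so $\theta\to0$ as $\eta\downarrow0$. By (18), $|\varepsilon|A\ge|\varepsilon|\theta-C\theta^3$, so $A\ge\theta/2$ for small $\eta$.

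Thus $\Omega_0=\Omega$. As $(u,\eta)\to(u_0,0)$, we therefore have $\theta\to0$ and $A/\theta\to1$. Equation (21) becomes $\kappa'A^3-\varepsilon A=m\eta$, with $\kappa'=\kappa+o(1)$. Since $A>0$, this implies
$$0\le A^2-\varepsilon_+/\kappa'\le C\eta^{2/3}.\tag{22}$$

### Step 4: the potential

Consider an edge of a finite tree, and let $x,x'$ be the values of the two rooted trees obtained by deleting it. By Schur's formula, $|c|^2\det\mathcal H$ is a factor independent of $s$ times
$$Z=\mathcal N(x')\,|1+x+\phi(x')|^2 .$$
Keeping only the second coordinate gives
$$Z\ge\mathcal N(x')\big(y+|s|y'/\mathcal N(x')\big)^2\ge4|s|yy'.$$

Expanding with (6) gives $Z=P^2+2\gamma PQ+Q^2$, where
$$P=|1+x||1+x'|,\qquad Q=|s||x||x'|,\qquad\gamma PQ=|s|yy'-\operatorname{Re}\big(s(g+|x|^2)(g'+|x'|^2)\big).$$
Since $\big|g+|x|^2\big|^2+y^2=|x|^2|1+x|^2$, Cauchy–Schwarz gives $|\gamma|\le1$.

The derivative of $\frac12\log Z$ with respect to $\log|s|$, at fixed argument of $s$, is $D=Q(\gamma P+Q)/Z$. As $(\gamma P+Q)^2\le Z$,
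$$|D|\le Q/\sqrt Z\le\tfrac12\sqrt{|s|hh'}.$$
Use Taylor expansion when $h,h'\le1/10$, and this bound otherwise. For all $x,x'$ we obtain
$$D=|s|yy'+O\big(|g||g'|+(h+h')^3\big).\tag{23}$$

The radial derivative of $F_n(u,\eta)$ is $1/n$ times a sum over edges. Each term is an affine function, with bounded coefficients, of the entries of $\mathcal H^{-1}$ at that edge. The locality estimate of Section 2 and bounded convergence therefore let us pass to the limit, after integrating along a radial segment.

With $x,x'$ independent and of root types $a,b$, and $w\sim\mathcal W_{ab}$, equations (23) and (19) give
$$\frac{\partial F(u,\eta)}{\partial\log|u|^2}=\frac12\sum_{a,b}\pi_a\pi_bp_{ab}\,E[D]=\frac{1+\varepsilon}2\langle\mathbf Ey,\mathsf K_1\mathbf Ey\rangle+O(\theta^3)=\Big(\frac12+o(1)\Big)A^2 .$$
Insert (22), integrate along a ray starting in $\{\varepsilon<0\}$, and let $\eta\downarrow0$. By (9), on almost every ray the initial value can be taken to be zero. Hence, outside a null set,
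$$F(u)=(1+o(1))\frac{\varepsilon_+^2}{4\kappa}\qquad(u\to u_0).$$

Finally, put $1/u=z_0+rz$, so that $\varepsilon=-2r\operatorname{Re}(\bar z_0z)/\rho+O(r^2)$. As $r\downarrow0$,
$$r^{-2}F\Big(\frac1{z_0+rz}\Big)\longrightarrow\frac{\big(\operatorname{Re}(\bar z_0z)\big)_-^2}{\kappa\rho^2}\qquad\text{in }L^1_{\rm loc}.$$
Apply $\Delta/2\pi$ in the variable $z$. The term $\bar d\log|\cdot|$ in Theorem 1 is harmonic near $z_0$, so the left side gives the rescaled measure in Theorem 2. The right side gives $(\pi\rho\kappa)^{-1}$ times Lebesgue measure on the half-plane. For positive measures, distributional convergence implies vague convergence. ∎
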